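\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ad}{\mathrm{ad}}

\title[Oscillatory Integrals with Measurable Coefficients]{Sparse Bounds for Maximal Oscillatory Singular Integrals with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a Calder\'on--Zygmund kernel, and let $P(x,y)$ be a polynomial in $x$ whose coefficients are arbitrary measurable functions of $y$. We show that
\[
\sup_{\epsilon>0}\Bigl|\int_{|x-y|>\epsilon}e^{2\pi iP(x,y)}K(x,y)f(y)\,dy\Bigr|
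\]
has a $(1,r)$ sparse bound with constant $O(1/(r-1))$, uniformly in the coefficients. The $L^r$ average can also be replaced by an $L\log L\log\log\log L$ average. In particular, the operator is of weak type $(1,1)$. Krause and Lacey proved the $(1,r)$ bound for convolution kernels and phases that are polynomial in both variables.
\end{abstract}

\maketitle

\section{Introduction}

We study oscillatory singular integrals on $\R^n$ through their maximal truncations
\[
T_{P,*}f(x)=\sup_{\epsilon>0}\Bigl|\int_{|x-y|>\epsilon}e(P(x,y))K(x,y)f(y)\,dy\Bigr|,\qquad e(t)=e^{2\pi it}.
\]
Throughout, $K$ is the kernel of an operator of norm at most one on $L^2$. We assume that $|K(x,y)|\le|x-y|^{-n}$ and that, for a fixed $0<\alpha\le1$,
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\frac{|x-x'|^\alpha}{|x-y|^{n+\alpha}},\qquad 2|x-x'|\le|x-y|.
\]
The classical results concern the principal value operator $T_P$.

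\begin{prior}[Ricci--Stein \cite{RS}, Chanillo--Christ \cite{CC}]
Let $K$ be a $C^1$ convolution kernel with $\alpha=1$, and $P$ a real polynomial in $(x,y)$. Then $T_P$ is bounded on $L^p$, $1<p<\infty$, and is of weak type $(1,1)$. The bounds are uniform over polynomials of a given degree.
\end{prior}

A family $\mathcal S$ of cubes is \emph{sparse} if its members $B$ have pairwise disjoint subsets of measure at least $(2\cdot3^n)^{-1}|B|$. The value of this constant is immaterial. Put
\[
\langle f\rangle_B=\frac1{|B|}\int_B|f|,\qquad
\langle g\rangle_{B,\Phi}=\inf\{\lambda>0:\langle\Phi(|g|/\lambda)\rangle_B\le1\}.
\]
Let $\|T:(1,\Phi)\|$ be the best constant $C$ such that
\[
\int|Tf|\,|g|\le C\sup_{\mathcal S\text{ sparse}}\sum_{B\in\mathcal S}|B|\langle f\rangle_B\langle g\rangle_{B,\Phi}
\]
for bounded, compactly supported $f,g$. When $\Phi(t)=t^r$ we write $r$ in place of $\Phi$.

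\begin{prior}[Krause--Lacey \cite{KL}]\label{t:KL}
For $K$ and $P$ as in Theorem A and $1<r<2$, one has $\|T_{P,*}:(1,r)\|\lesssim\frac1{r-1}$, uniformly over polynomials of a given degree.
\end{prior}

Our main result is that no assumption beyond measurability is needed on the way the phase depends on $y$. We also drop the convolution structure, and obtain a bound with a smaller average of $g$.

\begin{theorem}\label{t:main}
Let $d\ge1$, and let
\begin{equation}\label{e:P}
P(x,y)=\sum_{|\beta|\le d}\lambda_\beta(y)x^\beta,\qquad\lambda_\beta:\R^n\to\R\ \text{ measurable}.
\end{equation}
Then, with $\Phi_0(t)=t\log(e+t)\log\log\log(e^{e^e}+t)$,
\begin{align}
\|T_{P,*}:(1,r)\|&\lesssim\frac1{r-1},\qquad1<r\le2,\label{e:r}\\
\|T_{P,*}:(1,\Phi_0)\|&\lesssim1.\label{e:Phi}
\end{align}
The implied constants depend only on $n$, $d$ and $\alpha$.
\end{theorem}

\begin{corollary}\label{c:w}
Uniformly over the phases \eqref{e:P}, the operator $T_{P,*}$ maps $L^1(w)$ to $L^{1,\infty}(w)$ for $w\in A_1$, and is bounded on $L^p(w)$ for $1<p<\infty$ and $w\in A_p$.
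\end{corollary}

The variables cannot be exchanged in \eqref{e:P}, and there is no uniform $(1,1)$ sparse bound in this class. Both facts follow from a Kolmogorov-type example, given at the end of Section~\ref{s:main}.

Earlier extensions of Theorems A and B weaken the assumptions on the kernel, and keep the phase polynomial in both variables. For rough homogeneous kernels, which we do not treat, Chen and Ji \cite{CJ} proved the weak type bound and Chen and Lu \cite{CL} the $(1,r)$ bound. Sato \cite{Sa} proved weighted weak type bounds for Dini kernels. For non-convolution H\"older kernels, Sun and Wang obtained $(r,r)$ bounds; see \cite[Remark 1.4]{CL}.

Measurable coefficients bring in modulation invariance. For fixed $\epsilon$, the transpose of our operator is a linearization of the polynomial Carleson operator. Thus Theorem~\ref{t:main} contains the polynomial Carleson theorem of Lie \cite{L2} and Zorin-Kranich \cite{ZK}, which we do not use. In the other direction, without the supremum in $\epsilon$, a $(1,r)$ bound follows from that theorem by the methods of \cite{DL,Be}. Di Plinio and Fragkos \cite{DF} obtained the constant $1/(r-1)$ for multipliers with $n=d=1$.

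In the maximally truncated Carleson operator, the truncation and the polynomial are chosen by the same variable. In $T_{P,*}$ they are chosen by opposite variables. Cotlar's argument does not apply, since the tails oscillate at arbitrarily fine scales. To our knowledge, even the $L^2$ bound for $T_{P,*}$ is new.

We do not claim that $1/(r-1)$ is optimal, and we have not been able to replace $\Phi_0$ by $t\log(e+t)$. That bound would imply almost everywhere convergence of Fourier series in $L\log L$, the result of the recent preprint \cite{O}. The function $\Phi_0$ is the one in Antonov's theorem \cite{An}.

The proof has three parts.
\begin{enumerate}
\item A stopping time argument, in the manner of \cite{KL,CCDO}, reduces the theorem to the local estimate of Lemma~\ref{l:main}. The doubly exponential splitting of $g$ is as in \cite{An}.
\item We sort the scales attached to each point $y$ by the mass of the nearby points that have nearly the same phase. Mass, trees and antichains are Fefferman's ideas \cite{F}, adapted to polynomials in \cite{L2,ZK}. The principle that each mass level costs $O(1)$ near $L^1$ is Lie's \cite{L1}. Fragkos and Krause \cite{FK} also sort by a last significant scale and freeze the phase after trimming, using correlation in place of mass.
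\item A typical point is close in phase to few tree tops, and this makes the trees almost orthogonal. We then control the truncations by stopping a vector-valued martingale at its jumps, an idea that goes back to Bourgain's multi-frequency inequality \cite{Bo}.
\end{enumerate}

\subsection{Notation}
Implied constants depend only on $n,d,\alpha$. The cube $B(x,\rho)=x+[-\rho,\rho]^n$ has \emph{radius} $\rho$, and $B_k(y)=B(y,2^k)$. The dyadic cube of side $2^k$ containing $y$ is $I_k(y)$, so $I_k(y)\subset B_k(y)$. We write $\ell(I)$ for the side length of $I$, $\widehat I$ for its dyadic parent, and $\lambda I$ for its closed concentric dilate. The operator $\E_k$ averages over the dyadic cubes of side $2^k$. Let $M$ be the uncentered maximal function over cubes, and
\[
\mathcal Mh(z)=Mh(z)+\sup_{\epsilon>0}\Bigl|\int_{|x-z|>\epsilon}K(x,z)h(x)\,dx\Bigr|.
\]
By Cotlar's inequality, $\mathcal M$ is bounded on $L^2$.

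\section{Lemmas}

We record two standard facts about polynomials, and then the maximal inequality that will handle the truncations.

\subsection{Oscillatory Estimates}
Let $\mathcal P$ be the space of real polynomials on $\R^n$ of degree at most $d$, and let $D=\dim\mathcal P$. For a cube $B$, set $\|Q\|_B=\sup_{x,x'\in B}|Q(x)-Q(x')|$. This seminorm increases with $B$. If $B'\subset B$ have radii $\rho'$ and $\rho$, then equivalence of norms in finite dimensions gives
\begin{equation}\label{e:scale}
(\rho'/\rho)^d\|Q\|_B\lesssim\|Q\|_{B'}\lesssim(\rho'/\rho)\|Q\|_B.
\end{equation}

\begin{lemma}\label{l:vdc}
Let $B$ have radius $\rho$. Suppose that $|\varphi|\le1$ and $|\varphi(x)-\varphi(x')|\le(|x-x'|/\rho)^\alpha$ on $B$. Then, with $\gamma=\alpha/(2d)$,
\[
\Bigl|\int_Be(Q)\varphi\Bigr|\lesssim|B|(1+\|Q\|_B)^{-\gamma},\qquad Q\in\mathcal P.
\]
\end{lemma}

\begin{proof}
Rescale $B$ to a fixed cube in the unit ball, and assume $\|Q\|_B\ge1$. For $C^1$ amplitudes, \cite[Proposition 2.1]{SW} bounds the integral by $C\|Q\|_B^{-1/d}\|\varphi\|_{C^1}$. Extend $\varphi$ by composing with the nearest point projection onto $B$, and mollify at scale $h=\|Q\|_B^{-1/(2d)}$. This gives the bound $C(h^\alpha+h^{-1}\|Q\|_B^{-1/d})\lesssim h^\alpha$.
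\end{proof}

\subsection{Modulated Martingales}
Let $m$ range over a finite set. For each $m$, fix a measurable function $\phi_m$ of modulus one, a cube $U_m$, and a partition $\mathcal W_m$ of $\R^n$ into dyadic cubes. Let $\mathcal H_m$ consist of the $L^2$ functions that vanish off $U_m$ and are constant on each cube of $\mathcal W_m$.

\begin{lemma}\label{l:mart}
Suppose that
\begin{equation}\label{e:bessel}
\Bigl\|\sum_m\phi_mh_m\Bigr\|_2^2\le A\sum_m\|h_m\|_2^2\qquad\text{for all }h_m\in\mathcal H_m.
\end{equation}
Let $H_m\in\mathcal H_m$. Assume that $\E_kH_m$ vanishes off $U_m$ for every $k$, and vanishes identically for large $k$. Then for every cube $B$ and $\eta>0$,
\[
\int_B\sup_k\Bigl|\sum_m\phi_m\E_kH_m\Bigr|\le\eta\Bigl(|B|\sum_m|U_m|\Bigr)^{1/2}+\frac{A^{1/2}}\eta\sum_m\|H_m\|_2^2.
\]
\end{lemma}

\begin{proof}
Regard $H=(H_m)$ as $\ell^2$-valued. Fix an integer $\tau_0$ with $\E_{\tau_0}H=0$. Let $\tau_u(x)$ be the largest $k<\tau_{u-1}(x)$ with $|\E_kH(x)-\E_{\tau_{u-1}(x)}H(x)|>\eta$, or $-\infty$ if there is none. Set
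\[
H^u=\sum_k\one_{\{\tau_u\le k<\tau_{u-1}\}}(\E_k-\E_{k+1})H,\qquad u\ge1.
\]
The set in the $k$th term is a union of dyadic cubes of side $2^{k+1}$. Hence the $H^u$ are sums of the martingale differences $\Delta_IH$ over disjoint families of dyadic cubes $I$, and $\sum_u\|H^u\|_2^2\le\|H\|_2^2$. Each $\Delta_IH_m$ lies in $\mathcal H_m$, because it is zero when $I$ is contained in a cube of $\mathcal W_m$. So $H^u_m\in\mathcal H_m$.

Let $\nu(x)$ count the $u\ge1$ with $\tau_u(x)>-\infty$. Then $\eta^2\nu\le\sum_u|H^u|^2$. Every $\E_kH(x)$ is within $\eta$ of a sum $\sum_{u\le v}H^u(x)$ with $0\le v\le\nu(x)$. Therefore
\[
\sup_k\Bigl|\sum_m\phi_m\E_kH_m\Bigr|\le\eta\Bigl(\sum_m\one_{U_m}\Bigr)^{1/2}+\nu^{1/2}\Bigl(\sum_u\Bigl|\sum_m\phi_mH_m^u\Bigr|^2\Bigr)^{1/2}.
\]
Integrate, and apply Cauchy--Schwarz and \eqref{e:bessel}.
\end{proof}

\section{The Main Lemma}\label{s:main}

Fix an integer $\kappa$, the smallest scale in use. No estimate will depend on it. A \emph{system} on a dyadic cube $I_0$ consists of a finite, absolutely continuous measure $\mu$ on a nonempty measurable set $Y\subset I_0$, together with the following data, measurable in $y\in Y$: a polynomial $P_y\in\mathcal P$, a nonempty interval of integers $S(y)\subset[\kappa,\log_2\ell(I_0)]$, and functions $\psi_k(\cdot,y)$ for $k\in S(y)$.

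A \emph{packet} is a pair $(y,k)$ with $k\in S(y)$. A cube is \emph{admissible} if it contains $B_k(y)$ for some packet $(y,k)$. We require three conditions.
\begin{itemize}
\item[(S1)] $\mu(B)\le|B|$ for every admissible cube $B$.
\item[(S2)] $\psi_k(\cdot,y)$ vanishes off $B_k(y)$, has integral zero, and satisfies
\[
|\psi_k(x,y)|\lesssim2^{-kn},\qquad|\psi_k(x,y)-\psi_k(x',y)|\lesssim2^{-k(n+\alpha)}|x-x'|^\alpha.
\]
\item[(S3)] If $a\le b$ lie in $S(y)$, $z\in B_a(y)$ and $h\in L^2$, then
\[
\Bigl|\sum_{k=a}^b\int\psi_k(x,y)h(x)\,dx\Bigr|\lesssim\mathcal Mh(z).
\]
\end{itemize}
These conditions persist when $Y$ and the intervals $S(y)$ are shrunk. The cube $3I_0$ is admissible, so $\mu(Y)\lesssim|I_0|$. Moreover,
\begin{equation}\label{e:mass}
\mu\{y\in B:j\in S(y)\}\lesssim|B|\qquad\text{if $B$ has radius at least }2^j,
\end{equation}
since $2B$ is admissible when the set on the left is nonempty.

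For a measurable set $\mathcal A$ of packets, put
\[
T^k_{\mathcal A}(x)=\sum_{j\ge k}\int_{\{y:(y,j)\in\mathcal A\}}\psi_j(x,y)e(P_y(x))\,d\mu(y).
\]
We omit $\mathcal A$ when it consists of all packets. The function $T_*=\sup_k|T^k|$ is supported in $3I_0$. Let $\|g\|_{\ad}$ be the supremum of $\langle g\rangle_B$ over admissible cubes $B$.

\begin{lemma}\label{l:main}
There is $\varepsilon=\varepsilon(n,d,\alpha)>0$ such that, for every system on $I_0$ and every integer $N\ge1$,
\[
\int T_*\,|g|\lesssim\bigl(N\|g\|_{\ad}+2^{-\varepsilon N}\|g\|_\infty\bigr)|I_0|.
\]
\end{lemma}

The proof occupies Section~\ref{s:proof}. We first draw the consequences.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Phi(t)$ be $t^r$ or $\Phi_0(t)$, and let $C_\Phi$ be $1/(r-1)$ or $1$, respectively.

\emph{Reduction to one cube.}
Take a smooth $\theta$, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$. Put
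\[
K_j(x,y)=K(x,y)\bigl[\theta(2^{-j}(x-y))-\theta(2^{1-j}(x-y))\bigr].
\]
These kernels satisfy (S2), apart from the vanishing integral. They also satisfy (S3) for all $a\le b$. For $z=y$ this follows by comparison with sharp truncations, and replacing $y$ by $z$ changes the $k$th term by $O(2^{\alpha(a-k)}Mh(z))$.

Let $T_j$ have kernel $e(P)K_j$. Then $T_{P,*}f\lesssim Mf+\sup_k|\sum_{j\ge k}T_jf|$, and $M$ has a $(1,1)$ sparse bound. By monotone convergence we may restrict the supremum to $k\ge\kappa$. For dyadic $I$ define
\[
\mathcal T_If=\sup_{k\ge\kappa}\Bigl|\sum_{2^k\le2^j\le\ell(I)}T_j(f\one_I)\Bigr|,
\]
which is supported in $3I$. On the support of $g$, the restricted supremum is at most $\sum_I\mathcal T_If$, summed over the dyadic cubes of one large side length.

We will show that each dyadic $I_0$ with $\ell(I_0)=2^{k_0}\ge2^\kappa$ has disjoint dyadic subcubes $J$ such that $\sum|J|\le\frac12|I_0|$ and
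\begin{equation}\label{e:rec}
\int\mathcal T_{I_0}f\,|g|\le CC_\Phi|I_0|\langle f\rangle_{I_0}\langle g\rangle_{3I_0,\Phi}+\sum_J\int\mathcal T_Jf\,|g|.
\end{equation}
The iteration of \eqref{e:rec} ends at scale $2^\kappa$, and the triples of the cubes it produces form a sparse family. So \eqref{e:rec} implies the theorem.

\emph{Construction of a system.}
Restrict $f$ to $I_0$ and $g$ to $3I_0$, and normalize so that $\langle f\rangle_{I_0}=\langle g\rangle_{3I_0,\Phi}=1$. For a large constant $A=A(n,\alpha)$, the set
\[
\Omega=\{Mf+M\Phi(|g|)+\mathcal M\one_{3I_0}>A\}
\]
has measure at most $\frac12|I_0|$. Let the $J$ be the maximal dyadic cubes in $I_0\cap\Omega$. For $y\in Y=I_0$ set
\begin{gather*}
S(y)=\{k\in[\kappa,k_0]:I_k(y)\not\subset\Omega\},\qquad d\mu=A^{-1}|f|\,dy,\\
P_y(x)=P(x,y)+\tfrac1{2\pi}\arg f(y).
\end{gather*}
The pairs $(y,k)$ with $k\notin S(y)$ are accounted for by the last sum in \eqref{e:rec}. Every admissible cube contains a point outside $\Omega$. This gives (S1), and $\|g\|_{\ad}\lesssim1$.

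Next we correct the integrals of the kernels. Let $c_k(y)=\sum_{j=k}^{k_0}\int K_j(x,y)\,dx$, so that $c_{k_0+1}=0$. Apply (S3) for the $K_j$, with $h=\one_{3I_0}$ and $z\in I_k(y)\setminus\Omega$. It shows that $|c_k(y)|\lesssim1$ for $k\in S(y)$. Take a smooth $\varphi\ge0$ of integral one supported in $B(0,\frac12)$, let $\varphi_k=2^{-kn}\varphi(2^{-k}\cdot)$, and define
\[
\psi_k(x,y)=K_k(x,y)-c_k(y)\varphi_k(x-y)+c_{k+1}(y)\varphi_{k+1}(x-y).
\]
Then (S2) holds. So does (S3), since the corrections telescope. By telescoping and \eqref{e:mass}, using $K_j$ in place of $\psi_j$ changes any $T^k(x)$ by at most a constant times
\[
\one_{3I_0}(x)+\int\varphi_{\min S(y)}(x-y)\,d\mu(y).
\]
The integral of this function against $|g|$ is $O(\|g\|_{\ad}|I_0|)$. It therefore remains to prove that $\int T_*|g|\lesssim C_\Phi|I_0|$.

\emph{Splitting $g$.}
Let $h_l=2^{2^l}$. Put $g_0=g\one_{|g|\le h_0}$, and $g_l=g\one_{h_{l-1}<|g|\le h_l}$ for $l\ge1$. Lemma~\ref{l:main} with $N=\lceil2^{l+1}/\varepsilon\rceil$ gives, for any system on any dyadic cube $I$,
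\begin{equation}\label{e:gl}
\int T_*|g_l|\lesssim\bigl(2^l\|g_l\|_{\ad}+h_l^{-1}\bigr)|I|.
\end{equation}
This settles $g_0$. For $l\ge1$ we have $Mg_l\le Ah_{l-1}/\Phi(h_{l-1})$ off $\Omega$, and $\|g_l\|_{\ad}$ obeys the same bound. Since $\sum_l2^lh_{l-1}^{1-r}\lesssim1/(r-1)$, this proves \eqref{e:r}.

Now let $\Phi=\Phi_0$ and fix $l\ge1$, so that $Mg_l\lesssim2^{-l}$ off $\Omega$. For $\nu\ge0$ put $\lambda_\nu=2^{\nu-l}l^{-2}$ and $\Omega_\nu=\{Mg_l>\lambda_\nu\}$. Assign the packet $(y,k)$ to the least $\nu$ for which $I_k(y)\not\subset\Omega_\nu$. Only $O(\log(l+1))$ values of $\nu$ occur. For each $y$, the scales assigned to a given $\nu$ form an interval.

The packets assigned to $0$ form a system on $I_0$, for which $\|g_l\|_{\ad}\le\lambda_0$. Those assigned to $\nu\ge1$ form systems on the maximal dyadic cubes in $I_0\cap\Omega_{\nu-1}$, for which $\|g_l\|_{\ad}\le\lambda_\nu$. These cubes have total measure at most $\min\{|I_0|,C\|g_l\|_1/\lambda_\nu\}$. Applying \eqref{e:gl} to each system, we obtain
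\[
\int T_*|g_l|\lesssim l^{-2}|I_0|+\log(l+1)\bigl(2^l\|g_l\|_1+h_l^{-1}|I_0|\bigr).
\]
As $2^l\log(l+1)|g_l|\lesssim\Phi_0(|g_l|)$, the sum over $l$ is $O(|I_0|)$. This proves \eqref{e:Phi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:w}]
A $(1,r)$ sparse bound implies the $L^p(w)$ bound for $1<p<r'$ and $w\in A_p\cap RH_{(r'/p)'}$ \cite{BFP}. It also implies the weak $L^1(w)$ bound for $w\in A_1\cap RH_r$ \cite{FN}; for $w=1$ see \cite[Theorem E]{CCDO}. Every Muckenhoupt weight satisfies these reverse H\"older conditions when $r$ is close to $1$.
\end{proof}

Here is the example promised in the introduction. Let $n=d=1$, and let $K$ be a multiple of $1/(x-y)$. Choose rationally independent points $z_j\in[j,j+\frac1{10}]$ for $1\le j\le N$, and put
\[
F=\bigcup_{j=1}^N[j+\tfrac13,j+\tfrac23],\qquad h=\eta^{-1}\sum_{j=1}^N\one_{[z_j,z_j+\eta]}.
\]
By Kronecker's theorem there is a function $\xi$, constant on each interval of $F$, with $|e(\xi(y)z_j)-\operatorname{sgn}(z_j-y)|<\frac14$ for all $j$ and all $y\in F$. For small $\eta$,
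\[
\operatorname{Re}\int_F\int\frac{e(\xi(y)x)}{x-y}h(x)\,dx\,dy\gtrsim N\log N.
\]
An interval that meets both $F$ and the support of $h$ has length at least $\frac1{10}$. Hence, for sparse $\mathcal S$ and $1\le r<\infty$,
\[
\sum_{B\in\mathcal S}|B|\langle h\rangle_B\langle\one_F\rangle_{B,r}\lesssim\int(M\one_{[0,N+2]})^{1+1/r}\le C_rN.
\]
So the phases $\xi(y)x$ admit no uniform $(1,1)$ bound, and the phases $\xi(x)y$ admit no uniform $(1,r)$ bound.

\section{Proof of Lemma~\ref{l:main}}\label{s:proof}

\subsection{Tops and Levels}
For an admissible cube $B$ and $Q\in\mathcal P$, let
\[
E(B,Q)=\{y\in B\cap Y:\|P_y-Q\|_B\le1\}.
\]
For an integer $i\ge0$, call $(B,Q)$ \emph{$i$-heavy} if $\mu(E(B,Q))>2^{-i}|B|$. By (S1), no pair is $0$-heavy.

Select $i$-heavy pairs one at a time. At each step, consider the pairs whose sets $E(B,Q)$ miss all the sets already selected, and take one whose radius exceeds half the supremum of their radii. The radii are bounded, and each selected set has measure at least $2^{\kappa n-i}$, so the process stops. For each selected pair $(B',Q')$, call $(5B',Q')$ a \emph{top}.

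List all the tops from the levels $0,\dots,i$ as $(R_m,Q_m)$, $m\in\mathfrak M_i$. The sets selected at any one level are disjoint, so
\begin{equation}\label{e:count}
\sum_{m\in\mathfrak M_i}|R_m|\lesssim2^i|I_0|.
\end{equation}
For every $i$-heavy pair $(B,Q)$ there is $m\in\mathfrak M_i$ with
\begin{equation}\label{e:cover}
B\subset R_m,\qquad\|Q-Q_m\|_B\lesssim1.
\end{equation}
Indeed, let $(B',Q')$ be the first pair selected at level $i$ whose set meets $E(B,Q)$, say at $y$. The radius of $B$ is at most twice that of $B'$. Thus $B\subset5B'$, and $\|Q-Q'\|_B\le1+\|P_y-Q'\|_{5B'}\lesssim1$.

Let $b_i(y)$ be the largest $k\in S(y)$ such that
\begin{equation}\label{e:b}
B_k(y)\subset R_m\quad\text{and}\quad\|P_y-Q_m\|_{B_k(y)}\le1
\end{equation}
for some $m\in\mathfrak M_i$. If there is no such $k$, put $b_i(y)=\min S(y)-1$. Then $b_i(y)$ is nondecreasing in $i$, and $b_0(y)=\min S(y)-1$.

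The next lemma says that, above the scale $b_i$, few points are close to any one phase.

\begin{lemma}\label{l:dens}
There is an integer $t=t(n,d)\ge1$ with the following property. Let $i\ge0$, $\lambda\ge1$, $Q\in\mathcal P$ and $E\subset Y$. Suppose each $y\in E$ has a scale $a(y)\in S(y)$ with
\[
a(y)>b_i(y)+t+\log_2\lambda,\qquad\|P_y-Q\|_{B_{a(y)}(y)}\le\lambda.
\]
If $u,v\ge0$, and $v(y)\le u(z)$ for all $y\in E$ and $z\in B_{a(y)}(y)$, then
\[
\int_Ev\,d\mu\lesssim\lambda^D2^{-i}\int u\,dx.
\]
\end{lemma}

\begin{proof}
Let $\sigma(x)=\inf_{y\in E}(2^{a(y)}+|x-y|_\infty)$. This function is positive and $1$-Lipschitz for $|\cdot|_\infty$, and $\sigma(y)\le2^{a(y)}$ on $E$. Bound $v(y)$ by the average of $u$ over $B(y,\sigma(y)/4)$. For $x$ in that cube, $\frac34\sigma(y)\le\sigma(x)\le\frac54\sigma(y)$. By Fubini's theorem,
\[
\int_Ev\,d\mu\lesssim\int u(x)\,\frac{\mu\bigl(E\cap B(x,\sigma(x)/3)\bigr)}{\sigma(x)^n}\,dx.
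\]
Fix $x$ and let $B=B(x,2\sigma(x))$. This cube contains $B_{a(y_0)}(y_0)$ for some $y_0\in E$, so it is admissible. If $y\in E\cap B(x,\sigma(x)/3)$, then $2^{a(y)}\ge\frac23\sigma(x)$. Hence $B\subset4B_{a(y)}(y)$, and $\|P_y-Q\|_B\lesssim\lambda$ by \eqref{e:scale}. Since $\dim\mathcal P=D$, the set of these $y$ is covered by $O(\lambda^D)$ sets $E(B,Q')$ with $\|Q'-Q\|_B\lesssim\lambda$. It suffices to show that no such pair $(B,Q')$ is $i$-heavy.

If one were, \eqref{e:cover} would give $m\in\mathfrak M_i$ with $B\subset R_m$ and $\|P_{y_0}-Q_m\|_{B_{a(y_0)}(y_0)}\lesssim\lambda$. The scale $k=b_i(y_0)+1$ lies in $S(y_0)$, and \eqref{e:scale} gives $\|P_{y_0}-Q_m\|_{B_k(y_0)}\lesssim2^{-t}$. For large $t$, this contradicts the maximality of $b_i(y_0)$.
\end{proof}

\subsection{One Scale at Each Point}
Put $b_i^+(y)=b_i(y)+t+i$ and $\varepsilon=\gamma/(16D)$.

\begin{lemma}\label{l:one}
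Let $\mathcal A=\{(y,a(y)):y\in E\}$ be a set of packets with $a(y)>b_i^+(y)$. Then
\[
\bigl\|\sup_k|T^k_{\mathcal A}|\bigr\|_1\lesssim2^{-2\varepsilon i}|I_0|.
\]
\end{lemma}

\begin{proof}
Write $\Psi_y=\psi_{a(y)}(\cdot,y)e(P_y)$. If $a(y')\le a(y)$, then Lemma~\ref{l:vdc} gives
\[
|\langle\Psi_y,\Psi_{y'}\rangle|\lesssim2^{-na(y)}\bigl(1+\|P_y-P_{y'}\|_{B_{a(y')}(y')}\bigr)^{-\gamma}\one_{2B_{a(y)}(y)}(y').
\]
Fix $y$, let $\lambda=2^{i/(2D)}$, and consider the $y'\in E\cap2B_{a(y)}(y)$ with $a(y')\le a(y)$. By (S1), they have measure $O(2^{na(y)})$. Those for which the seminorm above is at most $\lambda$ have measure $O(2^{-i/2}2^{na(y)})$, by Lemma~\ref{l:dens} with $Q=P_y$, $v=1$ and $u=\one_{3B_{a(y)}(y)}$. Since $\lambda^{-\gamma}=2^{-8\varepsilon i}\ge2^{-i/2}$, we conclude that
\begin{equation}\label{e:TT}
\Bigl\|\int_{E'}\Psi_y\,d\mu(y)\Bigr\|_2^2\lesssim2^{-8\varepsilon i}\mu(E')\qquad\text{for all measurable }E'\subset E.
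\end{equation}

Let $Z_k=\int_{\{y\in E:a(y)\le k\}}\Psi_y\,d\mu(y)$, so that $\sup_k|T^k_{\mathcal A}|\le2\sup_k|Z_k|$. Summing the inequality $|Z_k|^2-|Z_{k-1}|^2\le2|Z_k-Z_{k-1}||Z_k|$ gives
\[
\int\sup_k|Z_k|^2\lesssim\int_E\langle Z_{a(y)}\rangle_{B_{a(y)}(y)}\,d\mu(y).
\]
Only points of $2B_{a(y)}(y)$ contribute to $Z_{a(y)}$ on $B_{a(y)}(y)$. By \eqref{e:TT}, (S1) and Cauchy--Schwarz, the integrand on the right is $O(2^{-4\varepsilon i})$. One more application of Cauchy--Schwarz, on $3I_0$, finishes the proof.
\end{proof}

\subsection{Forests}
Fix $i\ge1$. Whenever $b_i(y)>b_{i-1}(y)$, let $m(y)$ be the first $m\in\mathfrak M_i$ that satisfies \eqref{e:b} with $k=b_i(y)$. A \emph{forest of level $i$} is a measurable set of packets
\[
\mathcal F=\{(y,j):y\in E,\ j\in C(y)\},
\]
where each $C(y)$ is a nonempty interval of integers in $(b_{i-1}(y)+t,\,b_i(y)]$. The packets with $m(y)=m$ form the \emph{tree} $m$, and $E_m$ is the corresponding subset of $E$. Empty trees are ignored. Define
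\[
G_m(x)=\int_{E_m}\sum_{j\in C(y)}\psi_j(x,y)\,e\bigl(P_y(y)-Q_m(y)\bigr)\,d\mu(y),
\]
which is supported in $R_m$. Let $\rho_m$ be the radius of $R_m$, and let $s_m$ be the least integer with $2^{s_m}\ge\rho_m$. The functions
\[
X_m^k=\one_{k\le s_m}\E_kG_m
\]
are supported in $3R_m$.

We compare $T^k_{\mathcal F}$ with $\sum_me(Q_m)X^k_m$. For a packet $(y,j)$ of the tree $m$ and $x\in B_j(y)$, the estimate \eqref{e:scale} shows that
\[
e(P_y(x))=e(Q_m(x))\,e\bigl(P_y(y)-Q_m(y)\bigr)+O(2^{j-b_i(y)}).
\]
Also $j\le s_m$. Therefore, with $w_{j,k}(x,y)=|\one_{j\ge k}\psi_j(x,y)-\E_k[\psi_j(\cdot,y)](x)|$,
\begin{equation}\label{e:compare}
\begin{split}
\Bigl|T^k_{\mathcal F}(x)&-\sum_me(Q_m(x))X_m^k(x)\Bigr|\\
&\lesssim\sum_j\int_{\{y:(y,j)\in\mathcal F\}}\bigl(2^{j-b_i(y)}|\psi_j(x,y)|+w_{j,k}(x,y)\bigr)\,d\mu(y).
\end{split}
\end{equation}
The second error can be summed over all packets at once, because
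\begin{equation}\label{e:w}
\int_{\{y:j\in S(y)\}}w_{j,k}(x,y)\,d\mu(y)\lesssim2^{-\alpha|j-k|}.
\end{equation}
Indeed, if $j\ge k$, then $w_{j,k}\lesssim2^{-jn}2^{\alpha(k-j)}\one_{B_{j+1}(x)}(y)$, and \eqref{e:mass} applies. If $j<k$, then $w_{j,k}\lesssim2^{-kn}$, and $w_{j,k}=0$ unless $B_j(y)$ meets the boundary of $I_k(x)$. The set of these $y$ is covered by $O(2^{(k-j)(n-1)})$ cubes of radius $2^j$, and \eqref{e:mass} gives the bound $2^{j-k}$.

\begin{lemma}\label{l:tree}
For every forest of level $i$,
\[
\sum_m\|G_m\|_2^2\lesssim2^{-i}\mu(E),\qquad\sum_m\bigl\|\sup_k|X_m^k|\bigr\|_1\lesssim\bigl(\mu(E)|I_0|\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $h\in L^2$, let $v(y)=|\sum_{j\in C(y)}\int\psi_j(x,y)h(x)\,dx|^2$. By (S3), we can apply Lemma~\ref{l:dens} on $E_m$ at level $i-1$, with $Q=Q_m$, $\lambda=1$, $a(y)=\min C(y)$, and $u$ a constant multiple of $(\mathcal Mh)^2$. Thus
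\[
\Bigl|\int G_mh\Bigr|^2\le\mu(E_m)\int_{E_m}v\,d\mu\lesssim2^{-i}\mu(E_m)\|h\|_2^2.
\]
This gives the first bound. By Doob's inequality, $\|\sup_k|X_m^k|\|_1\lesssim|R_m|^{1/2}\|G_m\|_2$. The second bound now follows from Cauchy--Schwarz and \eqref{e:count}.
\end{proof}

After $O(i)$ scales are removed from both ends of each $C(y)$, we gain a power of $2^{-i}$.

\begin{lemma}\label{l:forest}
There is an integer $C_1=C_1(n,d,\alpha)\ge t$ such that the following holds with $L=C_1i$. If a forest of level $i$ has $C(y)\subset(b_{i-1}(y)+L,\,b_i(y)-L]$ for all $y\in E$, then
\[
\int_{3I_0}\sup_k\Bigl|\sum_me(Q_m)X_m^k\Bigr|\lesssim2^{-i/8}|I_0|.
\]
\end{lemma}

\begin{proof}
Set $\delta=2^{-i}$, $\Lambda=9\delta^{-2/\alpha}$ and $\Gamma=\delta^{-1/\gamma}$. We take $C_1\ge2/\alpha$, and impose one more condition on it below.

\emph{Removing crowded points.}
For $y\in E$ let $a(y)=b_{i-1}(y)+t+1$, which lies in $S(y)$. Put
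\begin{align*}
p(y)&=\#\{m\in\mathfrak M_i:B_{a(y)}(y)\subset13R_m,\ \|P_y-Q_m\|_{B_{a(y)}(y)}\le1\},\\
q(y)&=\#\{m\in\mathfrak M_i:y\in13R_m\}.
\end{align*}
By Lemma~\ref{l:dens} with $u=\one_{13R_m}$, a given $m$ is counted by $p$ on a set of measure $O(\delta|R_m|)$. By (S1), it is counted by $q$ on a set of measure $O(|R_m|)$. So \eqref{e:count} gives
\[
\int_E(p+\delta q)\,d\mu\lesssim|I_0|.
\]
The set where $p+\delta q>\delta^{-1/2}$ has measure $O(\delta^{1/2}|I_0|)$. By Lemma~\ref{l:tree}, its contribution to the integral we are estimating is $O(\delta^{1/4}|I_0|)$. We remove this set, and so assume that
\begin{equation}\label{e:pq}
p\le\delta^{-1/2},\qquad q\le\delta^{-3/2}\qquad\text{on }E.
\end{equation}

\emph{Making the trees piecewise constant.}
Let $\mathcal W_m$ consist of the maximal dyadic cubes $J$ such that $\Lambda J$ contains no cube $B_j(y)$ with $(y,j)$ in the tree $m$. These cubes partition $\R^n$. If a cube $B_j(y)$ of the tree meets $J\in\mathcal W_m$, then $2^j>(\Lambda-1)\ell(J)/4$. By (S2) and \eqref{e:mass}, the oscillation of $G_m$ on $J$ is therefore $O(\Lambda^{-\alpha})=O(\delta^2)$.

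Suppose that $J\in\mathcal W_m$ meets $3R_m$. Since $R_m\not\subset\Lambda J$, we have $(\Lambda-1)\ell(J)<8\rho_m$. As $\Lambda\ge9$, it follows that
\begin{equation}\label{e:13}
\ell(J)<2^{s_m},\qquad\Lambda\widehat J\subset13R_m.
\end{equation}

Let $\widetilde G_m$ be obtained by averaging $G_m$ over each cube of $\mathcal W_m$, and put $H_m=\widetilde G_m-\E_{s_m}\widetilde G_m$. By \eqref{e:13}, $H_m$ is constant on the cubes of $\mathcal W_m$. Each $\E_kH_m$ is supported in $3R_m$, and is zero for $k\ge s_m$. Clearly $\|H_m\|_2\le\|G_m\|_2$. All scales of the tree satisfy $j\le s_m-L$, so \eqref{e:w} gives $|\E_{s_m}G_m|\lesssim2^{-\alpha L}\le\delta^2$. Hence
\[
\sup_k|X^k_m-\E_kH_m|\lesssim\delta^2\one_{3R_m}.
\]
By \eqref{e:count}, we may replace every $X^k_m$ by $\E_kH_m$ at a total cost of $O(\delta|I_0|)$.

\emph{Almost orthogonality.}
We claim that \eqref{e:bessel} holds with $\phi_m=e(Q_m)$, $U_m=3R_m$ and $A\lesssim\delta^{-1/2}$.

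Let $V(x)$ be the set of trees $m$ with $x\in3R_m$, and let $J_m(x)$ be the cube of $\mathcal W_m$ containing $x$. Call $m,m'\in V(x)$ \emph{neighbors at $x$} if
\[
\|Q_m-Q_{m'}\|_{J_m(x)\cap J_{m'}(x)}\le\Gamma.
\]
Given a nonempty $V'\subset V(x)$, choose $m_0\in V'$ for which $J_0=J_{m_0}(x)$ is smallest. By the maximality of $J_0$ and \eqref{e:13}, the tree $m_0$ has a packet $(y_0,j)$ with
\begin{equation}\label{e:witness}
B_j(y_0)\subset\Lambda\widehat{J_0}\subset\Lambda\widehat{J_{m'}(x)}\subset13R_{m'}\qquad\text{for all }m'\in V'.
\end{equation}
Taking $V'=V(x)$, we find that $\#V(x)\le q(y_0)\le\delta^{-3/2}$.

Now take $V'$ to be the set of neighbors of a fixed $m$, which includes $m$ itself. For $m'\in V'$ we have $\|Q_{m'}-Q_{m_0}\|_{J_0}\le2\Gamma$. By \eqref{e:scale} and \eqref{e:b}, this gives $\|P_{y_0}-Q_{m'}\|_{B_j(y_0)}\lesssim\Lambda^d\Gamma$. Since $j-a(y_0)\ge L-t$,
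\[
\|P_{y_0}-Q_{m'}\|_{B_{a(y_0)}(y_0)}\lesssim2^{t-L}\Lambda^d\Gamma.
\]
We fix $C_1$ so large that the left side is at most $1$ for all $i\ge1$. Then, by \eqref{e:witness}, every $m'\in V'$ is counted by $p(y_0)$. By \eqref{e:pq}, each $m$ has at most $\delta^{-1/2}$ neighbors at $x$.

Let $h_m\in\mathcal H_m$, and expand $\|\sum_me(Q_m)h_m\|_2^2$. Split the $(m,m')$ term over the cubes $J$ of the common refinement of $\mathcal W_m$ and $\mathcal W_{m'}$. Both $h_m$ and $h_{m'}$ are constant on $J$. If $\|Q_m-Q_{m'}\|_J>\Gamma$, Lemma~\ref{l:vdc} bounds the contribution of $J$ by $C\delta\int_J|h_mh_{m'}|$. Consequently
\[
\Bigl\|\sum_me(Q_m)h_m\Bigr\|_2^2\lesssim\int\sum_{\substack{m,m'\text{ neighbors}\\\text{at }x}}|h_mh_{m'}|\,dx+\delta\int\Bigl(\sum_{m\in V(x)}|h_m|\Bigr)^2dx.
\]
By the two counting bounds, each term on the right is at most $\delta^{-1/2}\sum_m\|h_m\|_2^2$. This proves the claim.

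Finally, apply Lemma~\ref{l:mart} with $B=3I_0$. By \eqref{e:count} and Lemma~\ref{l:tree}, it gives the bound $C(\eta\delta^{-1/2}+\eta^{-1}\delta^{3/4})|I_0|$. Take $\eta=\delta^{5/8}$.
\end{proof}

\subsection{Conclusion of the Proof}
Fix $N$, and let $N'>N$ be large. For $1\le i\le N'$, let $\mathcal F_i$ be the forest of level $i$ given by
\[
C_i(y)=\begin{cases}(b_{i-1}(y)+t,\ b_i(y)],&i\le N,\\(b_{i-1}(y)+C_1i,\ b_i(y)-C_1i],&i>N,\end{cases}
\]
on the set of $y$ for which this interval of integers is nonempty. These forests are disjoint. The packets $(y,j)$ outside them fall into three classes.
\begin{itemize}
\item[(a)] Those with $j\le b_N^+(y)$. There are at most $Nt+t+N$ of these for each $y$.
\item[(b)] Those with $b_{i-1}^+(y)<j\le b_i^+(y)$ for some $N<i\le N'$. There are $O(i)$ of these for each $y$ and $i$.
\item[(c)] Those with $j>b_{N'}^+(y)$. There are at most $\log_2\ell(I_0)-\kappa+1$ of these for each $y$.
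\end{itemize}
Split (b) and (c) into sets with one scale at each point, and apply Lemma~\ref{l:one}. The maximal function of class (b) has $L^1$ norm
\[
\lesssim\sum_{i>N}i2^{-2\varepsilon i}|I_0|\lesssim2^{-\varepsilon N}|I_0|.
\]
Class (c) obeys the same bound once $N'$ is large enough.

Next apply \eqref{e:compare} to every forest, with the same $k$. Since the forests are disjoint, \eqref{e:w} shows that the errors $w_{j,k}$ add up to $O(1)$. For $i>N$, estimate the main terms by Lemma~\ref{l:forest}. Write $X^k_{i,m}$ for the functions attached to $\mathcal F_i$. We obtain, for all $k$ and all $x\in3I_0$,
\begin{equation}\label{e:final}
|T^k(x)|\lesssim1+\int\sum_{j\in S(y)}\omega(y,j)|\psi_j(x,y)|\,d\mu(y)+\sum_{i\le N}\sum_m|X_{i,m}^k(x)|+W(x).
\end{equation}
Here $W\ge0$ does not depend on $k$, and $\int_{3I_0}W\lesssim2^{-\varepsilon N}|I_0|$. The weight $\omega(y,j)$ equals $1$ on class (a), equals $2^{j-b_i(y)}$ on $\mathcal F_i$, and is zero otherwise. Thus
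\[
\sum_j\omega(y,j)\lesssim N+\sum_{i>N}2^{-C_1i}\lesssim N.
\]

Integrate against $|g|$ over $3I_0$. The first two terms of \eqref{e:final} contribute $O(N\|g\|_{\ad}|I_0|)$, and the last contributes $O(2^{-\varepsilon N}\|g\|_\infty|I_0|)$.

For the third term, partition $\R^n$ into the maximal dyadic cubes $J$ for which $3J$ is not admissible. If $B_j(y)$ meets $J$ for a packet $(y,j)$, then $2^j\ge\ell(J)$. So on $J$, the supremum defining $T_*$ may be restricted to $2^k\ge\ell(J)$. For these $k$, the functions $X^k_{i,m}$ are constant on $J$. Since $3\widehat J$ is admissible, $\int_J|g|\lesssim\|g\|_{\ad}|J|$. By Lemma~\ref{l:tree}, the third term therefore contributes at most a constant times
\[
\|g\|_{\ad}\sum_{i\le N}\sum_m\bigl\|\sup_k|X_{i,m}^k|\bigr\|_1\lesssim N\|g\|_{\ad}|I_0|.
\]
This proves Lemma~\ref{l:main}.\qed

\end{document}
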